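\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\gbar}{\overline{g}}
\newcommand{\Qt}{\widetilde{Q}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cut}{cut}

\begin{document}
\title[Conformal infinity and maximal volume growth]{Conformal infinity of manifolds with Ricci curvature bounded below and maximal volume growth}
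\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a conformal infinity from a lower bound on the Ricci curvature and the growth of the volume alone. Let $(M^{n+1},g)$ be complete, with $\ric\geq -ng$ up to an integrable error, and suppose that the volume of balls grows like $e^{nR}$. We prove that $M$ converges to the hyperbolic space along almost every ray, and that the endpoints of these rays form an $n$-rectifiable boundary with a canonical measurable conformal structure. Nothing is assumed about curvature decay, convexity, injectivity radius or topology. As an application, we solve the Dirichlet problem at infinity when $\ric\geq-ng$, and we classify the bounded harmonic functions in the equality case of Cheng's eigenvalue estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A complete metric $g$ on the interior $M$ of a compact manifold with boundary is \emph{conformally compact} if $\rho^2g$ extends to a metric $\gbar$ up to the boundary, where $\rho$ is a defining function. The conformal class that $\gbar$ induces on the boundary is the \emph{conformal infinity} of $g$. It is the basic datum in the theory of Poincar\'e--Einstein metrics and in the AdS/CFT correspondence, and one would like to know which intrinsic properties of $(M,g)$ force it to exist.

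The model for this question is the theorem of Bando, Kasue and Nakajima \cite{BKN}, which produces coordinates at infinity on manifolds with fast curvature decay and Euclidean volume growth. The hyperbolic case was studied by Bahuaud, Gicquaud, Hu, Qing and Shi \cite{Ba,BG,HQS,Gi} under two assumptions. The first is that the sectional curvature equals $-1+O(e^{-ar})$, where $r$ is the distance to a point. The second is that $M$ has an \emph{essential subset} \cite{BM}, that is, a compact totally convex domain outside of which the curvature is negative. Gicquaud \cite{Gi} then obtains a compactification of class $C^{0,a}$ if $0<a<1$, and of class $C^{1,\mu}$ for all $\mu<a-1$ if $1<a<2$. For Einstein metrics in dimension at least $7$, Gicquaud, Ji and Shi \cite{GJS} replace the first assumption by an $L^p$ bound on the Weyl tensor and keep the second.

The essential subset stands in for the volume condition of \cite{BKN}. The reason given in \cite{HQS} is that the ends of hyperbolic manifolds are too complicated to be controlled by volume growth. We show that volume growth does suffice once a null set of rays is discarded, and that curvature decay can then be replaced by a lower bound on the Ricci curvature.

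\medskip
Let $(M,g)$ be a complete connected non-compact manifold of dimension $n+1\geq2$, let $p\in M$ and $r=d(p,\cdot)$. We assume that
\begin{equation}\label{R}\tag{R}
\ric\geq -n\,(1+\kappa(r))\,g,\qquad \kappa\geq0\text{ non-increasing},\quad \int_0^\infty\kappa<\infty .
\end{equation}
Let $S$ be the unit sphere of $T_pM$ and $\gamma_v(s)=\exp_p(sv)$. Write $d\vol=\mathcal A(s,v)\,ds\,dv$, with $\mathcal A=0$ from the cut distance $\cut(v)$ on. By volume comparison, $\theta(v)=\lim_{s\to\infty}e^{-ns}\mathcal A(s,v)$ exists. The measure $\nu=\theta\,dv$ is carried by the compact set $\Sigma=\{\cut=\infty\}$ of directions of rays, and
\[
\nu(\Sigma)=n\lim_{R\to\infty}e^{-nR}\vol B(p,R).
\]
We say that $M$ has \emph{maximal volume growth} if this number is positive. The manifolds of \cite{Ba,BG,HQS,Gi} satisfy \eqref{R} and have maximal volume growth.

Write $v\sim v'$ if the rays $\gamma_v$ and $\gamma_{v'}$ stay at bounded distance, so that $\Sigma/\!\sim$ is a subset of the ideal boundary $M(\infty)$. A subset of $\Sigma$ is \emph{saturated} if it is a union of equivalence classes. In the manner of Hamenst\"adt \cite{Ha}, we measure how far apart two rays are by the time at which they separate:
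\[
\delta_s(v,v')=2\sinh\frac{d(\gamma_v(s),\gamma_{v'}(s))}{2},\qquad
\varrho(v,v')=e^{-\sup\{s\,:\,\delta_s(v,v')\leq1\}} .
\]
Our main result is the following.

\begin{theorem}\label{thmMain}
Assume that $(M,g)$ satisfies \eqref{R} and has maximal volume growth. Then $\nu$-almost all of $\Sigma$ is covered by countably many disjoint compact saturated sets $K$ with the following properties. There are a continuous map $u_\infty:K\to\bR^n$ and a continuous family $\gbar(v)$, $v\in K$, of inner products on $\bR^n$, both constant on equivalence classes, such that:
\begin{enumerate}[\upshape(i)]
\item As $s\to\infty$, $(M,g,\gamma_v(s))$ converges to $\bH^{n+1}$ in the pointed Gromov--Hausdorff sense, uniformly in $v\in K$.
\item There is a smooth map $u=(u^1,\dots,u^n)$, defined on the balls $B(\gamma_v(s),R)$ for $v\in K$ and $s\geq s(R)$, such that $u(\gamma_v(s))\to u_\infty(v)$. For every $R$, the Gram matrix of $d(e^{-r}),du^1,\dots,du^n$ for the metric $e^{-2r}g$ tends to $1\oplus\gbar(v)^{-1}$ in mean square on these balls.
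\item The quantities $|u_\infty(v)-u_\infty(v')|_{\gbar(v)}$ and $\varrho(v,v')$ are comparable on $K\times K$, and their ratio tends to $1$ as $\varrho\to0$. The map $u_\infty$ identifies $K/\!\sim$ with a compact subset of $\bR^n$.
\item The map $u_\infty$ sends $\nu|_K$ to the Riemannian measure of $\gbar$ on $u_\infty(K)$.
\end{enumerate}
Up to null sets, the union $\partial M\subset M(\infty)$ of the sets $K/\!\sim$ does not depend on $p$. Replacing $p$ by $q$ multiplies $\gbar$ by $e^{-2b_q}$ and $\nu$ by $e^{-nb_q}$, where $b_q(v)=\lim_{s\to\infty}(d(q,\gamma_v(s))-s)$.
\end{theorem}

By (iii), $\gbar$ is determined by $\varrho$. So $\partial M$ is a rectifiable space with a canonical conformal class of measurable Riemannian metrics. In particular, \emph{every complete Einstein manifold with $\ric=-ng$ and maximal volume growth has a conformal infinity} in this sense. For such a manifold the convergence in (i) is smooth by \cite{An,CC2}, so the sectional curvature tends to $-1$ along $\nu$-almost every ray. Theorem \ref{thmMain} may be contrasted with the Euclidean case, where $\ric\geq0$ and maximal volume growth do not make the rescaled spheres converge \cite{Pe}.

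Two examples show the limits of such a statement.
\begin{itemize}
\item One cannot ask for an open piece of boundary. Take disjoint closed round caps in $\bS^n$ whose union is dense but not of full measure. Remove the corresponding half-spaces from $\bH^{n+1}$ and double the remaining polyhedron. This complete hyperbolic manifold has maximal volume growth and empty domain of discontinuity.
\item One cannot allow $\kappa=O(1/r)$. The end $ds^2+e^{2s}(s^2dx^2+s^{-2}dy^2)$ over a torus has curvature $-1+O(1/s)$ and volume growth $e^{2R}$, but the conformal structure of its slices degenerates at every point.
\end{itemize}

\medskip
The boundary $\partial M$ also carries the Dirichlet problem at infinity, as the sphere at infinity does in pinched negative curvature \cite{AS}. Recall Cheng's estimate: if $\ric\geq-ng$, the bottom of the spectrum satisfies $\lambda_0(M)\leq n^2/4$. Equality holds for conformally compact Einstein manifolds whose conformal infinity has non-negative Yamabe invariant \cite{Lee}. In the general equality case, the ends were studied by Li and Wang \cite{LW1,LW2} and the spectrum in \cite{MRSV}. We find that equality always comes with a conformal infinity.

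\begin{theorem}\label{thmHarm}
Let $(M^{n+1},g)$ be complete with $\ric\geq-ng$.
\begin{enumerate}[\upshape(a)]
\item If $M$ has maximal volume growth, every bounded harmonic function has a limit along $\nu$-almost every ray, and every element of $L^\infty(\partial M)$ arises in this way.
\item If $\lambda_0(M)=n^2/4$, then $M$ has maximal volume growth, and taking limits is a bijection from the bounded harmonic functions onto $L^\infty(\partial M)$.
\end{enumerate}
\end{theorem}

Three ingredients of the proof come from \cite{Gi}: a conformal factor $t$ with $\Delta t\approx(n+1)t$ (see also \cite{Lee}), coordinates subject to a Neumann condition at infinity, and the equation for $\langle dt,du\rangle$. The difficulty is that volume comparison only makes $\hess(t)/t-g$ \emph{square} integrable along rays. As the second example shows, this does not make the compactified metric converge. Convergence comes from a cancellation. The Bochner formula expresses the radial derivative of the Gram matrix of the coordinates as a divergence plus a non-negative matrix, and the volume growth controls the trace of this matrix. The Gram matrix then behaves like a martingale with summable drift.

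We borrow several other ideas. Warped product limits appear in the work on maximal volume entropy \cite{LeW,Liu,CRX,Con}. Renormalizing a chart by its Gram matrix at every scale is a device of \cite{CN,CJN}. The construction of solutions with prescribed growth by a three circles argument is modeled on \cite{Di}. The cut-off along a set of rays is the one used in local Fatou theorems \cite[Chapter VII]{St}.

\medskip
Section \ref{secPrelim} contains the construction of $t$ and a first description of the limits of $M$ at infinity. In Section \ref{secHyp} we show that these limits are hyperbolic along almost every ray. Section \ref{secFatou} gives a criterion for a function to converge along almost every ray. The charts are constructed in Section \ref{secCharts} and estimated in Section \ref{secEst}. The two theorems are proved in Sections \ref{secEnd} and \ref{secHarm}.

\section{Preliminaries}\label{secPrelim}

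\subsection{Notation}
We assume \eqref{R} throughout and, enlarging $\kappa$, that $\kappa$ is smooth. Constants $C$ may depend on $(M,g,p)$ and on the set of rays under study. Any other dependence is shown by an index.

Let $J$ be a positive solution of $J''=(1+\kappa)J$ on $(0,\infty)$ with $J(0)=0$. The function $z=J'/J-1\geq0$ satisfies $z'\leq\kappa-2z$, so it is integrable at infinity and tends to $0$. We normalize $J$ by $e^{-s}J(s)\to1$. Then $\theta_s(v)=\mathcal A(s,v)/J(s)^n$ is bounded and decreases to $\theta(v)$. We set
\[
dm=J(r)^{-n}d\vol=\theta_s(v)\,ds\,dv .
\]
For $x=\gamma_v(s)$ with $L\leq s<\cut(v)$, we write $x^{-L}=\gamma_v(s-L)$. Since $\theta_s$ decreases,
\begin{equation}\label{eqBack}
\int_Z f(x^{-L})\,dm(x)\leq\int_{Z^{-L}}f\,dm\qquad\text{for } f\geq0 .
\end{equation}
Since $r\geq|d(x,\cdot)-r(x)|$, comparison also gives $\vol B(x,R)\leq Ce^{nR}$ for all $x$.

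We freely use local volume doubling, the local Poincar\'e inequality and the Gaussian bounds on the heat kernel and its derivatives. The segment inequality \cite[Theorem 2.11]{CC1} states that, for $Z_1,Z_2\subset B(x,R)$ and $f\geq0$,
\[
\int_{Z_1\times Z_2}\Big(\int_{[z_1,z_2]}f\Big)dz_1\,dz_2\leq C_R(\vol Z_1+\vol Z_2)\int_{B(x,2R)}f .
\]
If $|\Delta u|\leq C|\nabla u|+c$ on $B(x,1)$, then
\begin{equation}\label{eqLocal}
\sup_{B(x,1/2)}(|u|+|\nabla u|)\leq C\Big(\fint_{B(x,1)}u^2\Big)^{1/2}+Cc .
\end{equation}
This follows from Moser iteration and, by absorption, from the gradient estimate $|\nabla u|\leq C(\eta^{-1}\sup|u|+\eta\sup|\Delta u|)$ at the center of a ball of radius $\eta\leq1$.

Finally we use \cite[Theorem 4.4]{AH}. Suppose that, along a measured Gromov--Hausdorff convergent sequence with Ricci curvature bounded below, functions $u_i$ with locally bounded gradients and Laplacians converge locally uniformly to $u$. Then, locally in $L^2$, $\nabla u_i\to\nabla u$ strongly and $\Delta u_i\to\Delta u$ weakly.

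\subsection{The conformal factor}
For a smooth function $t>0$ we set
\[
w=\log t,\qquad \omega=\nabla w,\qquad T=\frac{\hess t}{t}-g,\qquad h=(n+1)t-\Delta t .
\]
We also set $\cR=\ric+n(1+\kappa(r))g\geq0$.

\begin{lemma}\label{lmT}
One can choose $t$ so that $w-r$, $\omega$ and $h/t$ are bounded and
\[
\err=|T|^2+\cR(\omega,\omega)+|w-\log J(r)|+|\omega-\nabla r|+\frac{|h|+|\nabla h|}{t}+\kappa(r-2)
\]
is $m$-integrable on $\{r\geq2\}$.
\end{lemma}

\begin{proof}
Let $J_0$ be smooth, positive, non-decreasing, constant near $0$ and equal to $J$ on $[1,\infty)$. Let $t_0=J_0(r)$ and $\sigma=(n+1)t_0-\Delta t_0$. By Laplacian comparison, $\sigma$ is a measure and $t_0^{-n-1}$ is integrable for its negative part. If $\chi$ is a non-increasing cut-off function, then
\[
\int\chi(r)\,t_0^{-n-1}d\sigma\leq(n+1)\int\chi(r)\,t_0^{-n}\Big(1-\frac{J_0'(r)^2}{J_0(r)^2}\Big)d\vol\leq C .
\]
Hence $\int e^{-(n+1)r}d|\sigma|<\infty$. We define $t=e^{-(n+1)}e^{\Delta}t_0$, so that
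\[
t=t_0-\int_0^1e^{-(n+1)\tau}e^{\tau\Delta}\sigma\,d\tau,\qquad h=e^{-(n+1)}e^{\Delta}\sigma .
\]
The Gaussian bounds give $C^{-1}e^r\leq t\leq Ce^r$ and $|\nabla t|+|\Delta t|\leq Ct$. They also show that $e^{\tau\Delta}$ and $\sqrt\tau\,\nabla e^{\tau\Delta}$ are bounded for the $L^1$ norm with weight $e^{-(n+1)r}$, uniformly in $\tau\leq1$. This proves that all the terms of $\err$ but the first two are integrable.

In particular $q=|\nabla t|^2-t^2$ satisfies $\int|q|\,t^{-n-2}d\vol<\infty$. The Bochner formula reads
\[
\tfrac12\Delta q=t^2\big(|T|^2+\cR(\omega,\omega)\big)-n\kappa|\nabla t|^2-th-\langle\nabla t,\nabla h\rangle .
\]
We integrate it against $\chi(w)t^{-n-2}$, whose Laplacian is $O(t^{-n-2})$, and let $\chi$ increase to $1$. This bounds the first two terms.
\end{proof}

Let $d\mu=t^{-n}d\vol$, and let $\dv_\mu=\dv-n\langle\omega,\cdot\rangle$ be the associated divergence. On $\{r\geq2\}$ the measures $\mu$ and $m$ are comparable, and
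\begin{equation}\label{eqOmega}
\begin{gathered}
\nabla\omega=g-\omega\otimes\omega+T,\\
\Big|\frac{d\mu}{dm}-1\Big|+\big||\omega|^2-1\big|+|\tr T|+|\Delta w-n|+|\dv_\mu\omega|\leq C\min(1,\err).
\end{gathered}
\end{equation}

\subsection{Limits at infinity}
Let $a_R(x)$ be the average of $\err$ on $B(x,R)$.

\begin{definition}
A sequence $x_i\to\infty$ is \emph{admissible} if $a_R(x_i)\to0$ for every $R$. A subset of $M$ is admissible if all its divergent sequences are. A compact set $E\subset\Sigma$ is admissible if the union of its rays is.
\end{definition}

A sequence at bounded distance from an admissible one is admissible. The next lemma, applied to $\err$, shows that admissible sets exhaust $\nu$.

\begin{lemma}\label{lmEgorov}
Let $f\geq0$ be $m$-integrable outside a compact set. There are compact sets $E\subset\Sigma$, with $\nu(\Sigma\setminus E)$ arbitrarily small, such that for every $R$ the average of $f$ on $B(\gamma_v(s),R)$ tends to $0$ uniformly in $v\in E$.
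\end{lemma}

\begin{proof}
Let $f_R(x)$ be the average of $f$ on $B(x,R)$. By doubling and Fubini's theorem, $f_R$ is $m$-integrable at infinity. Since $\theta_s\geq\theta$, we get $\int^\infty f_R(\gamma_v(s))\,ds<\infty$ for $\nu$-almost every $v$. As $f_R(x)\leq C_Rf_{R+1}(x')$ when $d(x,x')\leq1$, it follows that $f_R(\gamma_v(s))\to0$. We conclude by Egorov's theorem.
\end{proof}

\begin{lemma}[Warped product limits]\label{lmWarped}
Let $x_i$ be admissible and let $c_i$ be comparable to $\vol B(x_i,1)$. A subsequence of $(M,d,\vol/c_i,x_i)$ converges to a space $(X,d,\mm,x)$ of the following form. We have $X=\bR\times Y$ with $Y$ a geodesic space, $\mm=e^{nb}db\otimes\mm_Y$, and
\begin{equation}\label{eqDist}
\cosh d\big((b,y),(b',y')\big)=\cosh(b-b')+\tfrac12e^{b+b'}d_Y(y,y')^2 .
\end{equation}
Both $r-r(x_i)$ and $w-r(x_i)$ converge to the coordinate $b$. Limits of minimizing geodesics issued from $p$ lie in the \emph{vertical lines} $\bR\times\{y\}$.
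\end{lemma}

\begin{proof}
The limit is an $\mathrm{RCD}(-n,n+1)$ space. The function $w-r$ is Lipschitz and tends to $0$ in mean, so $r-r(x_i)$ and $w-r(x_i)$ have a common limit $b$. By \eqref{eqOmega} and \cite{AH}, $|\nabla b|=1$ and $\Delta b=n$. An $\mathrm{RCD}(-n,n+1)$ space carrying such a function is isomorphic to a warped product $\bR\times_{e^b}Y$ \cite[Theorem 1.2]{Con}; see also \cite{GM}. Formula \eqref{eqDist} is the distance in this product. It shows that $d=|b-b'|$ only on vertical lines, which gives the last statement.
\end{proof}

\begin{lemma}[Backward contraction]\label{lmContr}
Let $Z$ be an admissible union of minimizing segments issued from $p$, and let $R\geq1$. There are $s_R$ and a function $\epsilon_R$ tending to $0$ at infinity with the following property. If $\gamma_v$ and $\gamma_{v'}$ minimize on $[0,s]$, $\gamma_v([0,s])\subset Z$ and $\delta_s(v,v')\leq R$, then
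\[
|\delta_\tau(v,v')-e^{\tau-s}\delta_s(v,v')|\leq\epsilon_R(\tau)\qquad\text{for }s_R\leq\tau\leq s .
\]
\end{lemma}

\begin{proof}
By \eqref{eqDist}, two points of $X$ on the same level $b$ satisfy $2\sinh(d/2)=e^bd_Y$. Lemma \ref{lmWarped} and compactness thus give the estimate for $s-1\leq\tau\leq s$. In particular $\delta_{s-1}\leq R$ if $s$ is large, so we can iterate. The errors are summed against a geometric series.
\end{proof}

We record some consequences. Let $E$ be admissible, $v\in E$ and $v'\in\Sigma$. If $\delta_s(v,v')$ is bounded along some sequence $s\to\infty$, then it tends to $0$, and hence $\delta_\tau(v,v')\leq\epsilon_1(\tau)$ for all $\tau\geq s_1$. So $v\sim v'$ if and only if $\varrho(v,v')=0$, and the saturation of $E$ is compact and admissible.

Now let $K$ be compact, saturated and admissible, and let $d_K$ be the distance to the union of its rays. For every $R$ there is $L_R$ such that, for $s<\cut(v)$,
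\begin{equation}\label{eqExit}
d_K(\gamma_v(s))\leq R\quad\Longrightarrow\quad d_K(\gamma_v(\tau))<1\ \text{ for }L_R\leq\tau\leq s-L_R .
\end{equation}
The same $L_R$ works for all compact saturated subsets of $K$. Thus each minimizing segment spends a bounded time in $\{1\leq d_K\leq R\}$. Moreover $d_K(\gamma_v(s))\to\infty$ if $v\in\Sigma\setminus K$. Therefore, for every $R\geq1$,
\begin{equation}\label{eqLayer}
m\{1\leq d_K\leq R\}<\infty,\qquad \nu(K)=\lim_{s\to\infty}m\{d_K\leq R,\ s<r<s+1\} .
\end{equation}

\section{Hyperbolic geometry along almost every ray}\label{secHyp}

The space $Y$ of Lemma \ref{lmWarped} may be singular or collapsed. We show that this does not happen along a typical ray.

\subsection{An almost monotone volume}
Let $F_1(c)=(1+\frac1n-c)_+^2$ and $F(c)=cF_1(c)-n\int_c^\infty F_1$. Then $F'=cF_1'+(n+1)F_1$. The function $F$ is positive on $[1,1+\frac1n)$ and vanishes afterwards. We define
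\[
V(x)=c_F\int_MF(\cosh d(x,z))\,dz ,
\]
where $c_F$ is chosen so that $V=1$ on $\bH^{n+1}$. The function $V$ is $C^1$ and comparable to $\vol B(x,1)$. Moreover $\log V$ is Lipschitz, and $V\leq1+o(1)$ at infinity. We set $k=4n+6$.

\begin{lemma}\label{lmMono}
For each $L\geq1$ there is $R$ with the following property. Suppose that $s$ is large, $0\leq\tau\leq L$, $\gamma_v$ minimizes on $[0,s+\tau]$ and $a=a_R(\gamma_v(s))\leq1$. Then
\[
\log V(\gamma_v(s+\tau))\geq\log V(\gamma_v(s))-C_L\,a^{1/k}.
\]
\end{lemma}

\begin{proof}
Let $d(x,z)\leq2$, $c=\cosh d(x,z)$ and $I=\int_{[x,z]}|T|$. Along the segment $[x,z]$ we have $t''-t=O(t|T|)$. Integrating this equation gives
\begin{align*}
\langle\nabla t(x),\nabla_xc\rangle&=c\,t(x)-t(z)+O(t(x)I),\\
\langle\nabla t(z),\nabla_zc\rangle&=c\,t(z)-t(x)+O(t(x)I).
\end{align*}
Let $\approx$ denote equality up to $Ct(x)\int_{B(x,2)}(I+\err(z))\,dz$. Then
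\begin{align*}
c_F^{-1}\langle\nabla t,\nabla V\rangle(x)&\approx\int F'(c)\,(c\,t(x)-t(z))\,dz,\\
0=\int\dv_z(F_1(c)\nabla t)\,dz&\approx\int\big(F'(c)\,t(z)-F_1'(c)\,t(x)\big)\,dz .
\end{align*}
The sum of the right-hand sides is $t(x)$ times
\[
\int\big((c^2-1)F_1'+(n+1)cF_1\big)dz=\int F_1(c)\,\big((n+1)c-\Delta_zc\big)\geq-C\kappa(r(x)-2)V(x).
\]
Let $\zeta$ be the negative part of $\langle\nabla r,\nabla\log V\rangle$. We have shown that
\[
\zeta(x)\leq C\err(x)+C\fint_{B(x,2)}(I+\err(z))\,dz .
\]
By the segment inequality, for a suitable $R$, the average of $\zeta$ on $B(\gamma_v(s),2L+2)$ is at most $C_La^{1/2}$.

Let $\eta\leq1$. Using the segment inequality again, we find a minimizing segment $\gamma$ from $B(\gamma_v(s),\eta)$ to $B(\gamma_v(s+\tau),\eta)$ which meets the cut locus of $p$ in a null set and satisfies $\int_\gamma\zeta\leq C_L\eta^{-n-1}a^{1/2}$. Its length exceeds the increment of $r$ by at most $4\eta$, so $\int_\gamma|\dot\gamma-\nabla r|^2\leq8\eta$. Hence $\log V$ decreases by at most $C_L(\eta^{1/2}+\eta^{-n-1}a^{1/2})$ from $\gamma_v(s)$ to $\gamma_v(s+\tau)$. We take $\eta=a^{1/(2n+3)}$, or let $\eta\to0$ if $a=0$.
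\end{proof}

From now on we take $c_i=V(x_i)$ in Lemma \ref{lmWarped}, and we assume that $V(x_i)\to V_0\in[0,1]$. Then $V/V(x_i)$ converges locally uniformly to $V_X=c_F\int F(\cosh d)\,d\mm$.

\begin{lemma}\label{lmLimitV}
The function $V_X(b,y)$ is non-decreasing in $b$. For $\mm_Y$-almost every $y$, it tends to $1/V_0\in[1,\infty]$ as $b\to\infty$.
\end{lemma}

\begin{proof}
Every vertical segment is a limit of pieces of minimizing geodesics issued from $p$, so monotonicity follows from Lemma \ref{lmMono}. By \eqref{eqDist},
\[
V_X(b,y)=c_F\iint F\big(\cosh\tau+\tfrac12e^{\tau}e^{2b}d_Y(y,y')^2\big)\,e^{n\tau}d\tau\;e^{nb}d\mm_Y(y').
\]
It is therefore enough to show that $\mm_Y(B(y,\eta))/(|\bB^n|\eta^n)\to1/V_0$ as $\eta\to0$, for almost every $y$.

If $V_0>0$, then $V_0\mm$ is the $(n+1)$-dimensional Hausdorff measure, and its blow-up at almost every point is $\bR^{n+1}$ with the Lebesgue measure \cite[Theorems 2.1 and 5.9]{CC2}. By \eqref{eqDist}, this blow-up is the product of $\bR$ with a blow-up of $Y$. The claim follows.

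If $V_0=0$, then $X$ has Hausdorff dimension at most $n$ \cite[Theorem 3.1]{CC2}. The $(n+1)$-dimensional density of $\mm$, which exists by the Bishop--Gromov inequality, is then infinite almost everywhere. Since a small ball of radius $\eta$ about $(b,y)$ lies in $[b-\eta,b+\eta]\times B(y,2e^{-b}\eta)$, the claim follows again.
\end{proof}

\subsection{Decay of the volume deficit}
Let $E$ be admissible and $E_s=\{\gamma_v(s):v\in E\}$.

\begin{lemma}\label{lmImprove}
Given $\alpha,\eta\in(0,\frac12)$, there is $L\geq1$ such that the following holds for large $s$. Let $x\in E_s$, and let $\mathcal N\subset E_{s+L}$ be a $1$-separated set with $\mathcal N^{-L}\subset B(x,1)$. Then
\[
\sum_{z\in\mathcal N}V(z)\leq Ce^{nL}V(x).
\]
If moreover $V\leq\min(1-\alpha,V(x)/\eta)$ on $\mathcal N$, then $C$ can be replaced by $\eta$.
\end{lemma}

\begin{proof}
For any $L$ and for large $s$, the backward map sends the disjoint balls $B(z,\frac12)$ into $B(x,3)$. So the first inequality follows from \eqref{eqBack}.

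The limits $(X,\mm,x,b,V_0)$ obtained along the rays of $E$ form a sequentially compact family. We set
\[
\Theta_X(L)=\mm\Big\{(b,y)\in\overline B(x,3):V_X(b+L,y)\leq\min\Big(\frac{1-\alpha/2}{V_0},\frac2\eta\Big)\Big\}.
\]
This quantity is upper semicontinuous in $X$, and it decreases to $0$ as $L\to\infty$ by Lemma \ref{lmLimitV}. By Dini's argument, it does so uniformly in $X$.

Suppose that the second inequality fails for some $L$ and arbitrarily large $s$. Then some $X$ contains a finite $1$-separated set $\mathcal N\subset\{b=L\}$ with $\mathcal N^{-L}\subset\overline B(x,1)$ and
\[
\sum_{\mathcal N}V_X\geq\eta e^{nL},\qquad V_X\leq\min\Big(\frac{1-\alpha}{V_0},\frac1\eta\Big)\text{ on }\mathcal N .
\]
The balls $B(z,\alpha/C)$, $z\in\mathcal N$, are disjoint and have measure at least $C^{-1}\alpha^{n+1}V_X(z)$. Since $\log V_X$ is Lipschitz, their translates by $-L$ lie in the set that defines $\Theta_X(L)$. Hence $\Theta_X(L)\geq C^{-1}\alpha^{n+1}\eta$, which is false for large $L$.
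\end{proof}

\begin{definition}
A compact saturated set $E\subset\Sigma$ is \emph{regular} if it is admissible and $V(\gamma_v(s))\to1$ uniformly in $v\in E$.
\end{definition}

\begin{prop}\label{propRegular}
Countably many regular sets cover $\nu$-almost all of $\Sigma$. Along the rays of a regular set, every limit in Lemma \ref{lmWarped} is $\bH^{n+1}=(\bR\times\bR^n,\,db^2+e^{2b}dy^2)$, and $\vol$ converges to the hyperbolic volume.
\end{prop}

\begin{proof}
Let $E$ be admissible. Fix $\alpha$ and set
\[
\Psi=\Big(\frac1V-\frac1{1-\alpha}\Big)_+^k,\qquad Z(s)=\sup_{\mathcal N}\ e^{-ns}\sum_{x\in\mathcal N}\Psi(x)V(x),
\]
where $\mathcal N$ runs over the $1$-separated subsets of $E_s$. Let $\eta$ be small and let $L$ be given by Lemma \ref{lmImprove}.

Choosing points in decreasing order of $\Psi$, we obtain a $1$-separated set $\mathcal N_0\subset E_s$ such that every $x'\in E_s$ lies in some $B(x,1)$ with $x\in\mathcal N_0$ and $\Psi(x)\geq\Psi(x')$. Let $\mathcal N\subset E_{s+L}$ be $1$-separated. To each $z\in\mathcal N$ we assign such a point $x$ for $x'=z^{-L}$. For large $s$, Lemma \ref{lmMono} gives
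\[
\Psi(z)\leq4^k\Psi(x)+C_La_{R+1}(x).
\]
If $V(z)>\min(1-\alpha,V(x)/\eta)$, we have the better bound $\Psi(z)\leq\eta\Psi(x)$. We apply the first part of Lemma \ref{lmImprove} to these points and the second part to the others. Summing over $\mathcal N_0$, we get
\[
Z(s+L)\leq(C+4^k)\,\eta\,Z(s)+C_L\int_{|r-s|\leq R+1}\err\,dm .
\]
We choose $\eta$ with $(C+4^k)\eta\leq\frac12$. Then $\sum_NZ(s+NL)<\infty$.

Since $\nu\{v:\gamma_v(s)\in B(x,1)\}\leq m(B(x,2))\leq Ce^{-ns}V(x)$, we also have $\int_E\Psi(\gamma_v(s))\,d\nu\leq CZ(s)$. So $\Psi(\gamma_v(s+NL))\to0$ for almost every $v\in E$, and Lemma \ref{lmMono} yields $\liminf_{s\to\infty}V(\gamma_v(s))\geq1-\alpha$. As $\alpha$ is arbitrary, $V\to1$ along almost every ray. Egorov's theorem and saturation give the first statement.

Now let $E$ be regular. Since $V\to1$ and $F>0$ near $1$, the balls of a fixed small radius centered on the rays of $E$ have almost the hyperbolic volume. They therefore converge to hyperbolic balls \cite{CC1,CC2}. So $X$ is hyperbolic on balls of a fixed radius centered on the vertical line $\bR\times\{y\}$ through $x$. On such a ball, the equations $|\nabla b|=1$ and $\Delta b=n$ and the Bochner formula give $\hess b=g-db^2$. The levels of $b$ are thus pieces of horospheres. By \eqref{eqDist}, $B(y,e^{-b}/C)\subset Y$ is a Euclidean ball. Letting $b\to-\infty$, we get $Y=\bR^n$. The convergence of the volume is \cite[Theorem 5.9]{CC2}.
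\end{proof}

\section{Convergence along almost every ray}\label{secFatou}

In this section $K$ is a regular set. For $v\in K$ we define
\begin{gather*}
S_R(v,s)=\{v'\in S:\cut(v')>s,\ \delta_s(v,v')\leq R\},\qquad S(v,s)=S_1(v,s),\\
\mathrm{Sh}(v,s)=\{\gamma_{v'}(\tau):v'\in S(v,s),\ s<\tau<\cut(v')\}.
\end{gather*}
We denote by $K(v,s)$ the saturation of $K\cap S(v,s)$. It is a compact neighborhood of $v$ in $K$ contained in $S_{1+o(1)}(v,s)$. For large $s$ it avoids any given compact saturated subset of $K$ that does not contain $v$.

Uniformly in $v\in K$, we have
\begin{equation}\label{eqDisc}
\int_{S_R(v,s)}\theta_s\,dv'=(|\bB^n|R^n+o(1))\,e^{-ns}.
\end{equation}
Indeed, the left-hand side lies between the $m$-measures of the regions swept by these geodesics during $[s,s+1]$ and during $[s-1,s]$. In the limit $e^{ns}m$ becomes $db\,dy$, the first region fills $\{0<b<1,\ |y|<R\}$, and the second is contained in $\{-1\leq b\leq0,\ |y|\leq R\}$.

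By Lemma \ref{lmContr}, for $v,v'\in K$ and large $s$,
\begin{equation}\label{eqEngulf}
s'\geq s-1,\quad S_2(v,s)\cap S_2(v',s')\neq\emptyset\quad\Longrightarrow\quad v'\in S(v,s-4).
\end{equation}
From any family of sets $S(v,s)$, or $K(v,s)$, we can select a disjoint subfamily such that each member of the family, with parameter $s'$, meets a selected set with parameter $s\leq s'+1$. It suffices to take maximal disjoint families for $s$ in successive unit intervals.

\begin{lemma}[Density]\label{lmDensity}
Let $\zeta\geq0$ be $m$-integrable. For $\nu$-almost every $v\in K$,
\[
\nu(K\cap S(v,s))=(|\bB^n|+o(1))\,e^{-ns},\qquad\int_{\mathrm{Sh}(v,s)}\zeta\,dm=o(e^{-ns}).
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the finite measure on $S\times(0,\infty]$ which is the sum of $\zeta\theta_\tau\,dv\,d\tau$, of $dv\,(-d_\tau\theta_\tau(v))$, and of $\nu|_{S\setminus K}$ placed at $\tau=\infty$. The set $\widehat S(v,s)=S(v,s)\times(s,\infty]$ has measure
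\[
\Lambda(\widehat S(v,s))=\int_{\mathrm{Sh}(v,s)}\zeta\,dm+\Big(\int_{S(v,s)}\theta_s\,dv'-\nu(K\cap S(v,s))\Big),
\]
and both terms are non-negative. By \eqref{eqDisc}, we must show that this is $o(e^{-ns})$ for almost every $v$.

Let $\mathcal U_\tau$ be the union of the sets $\widehat S(v,s)$ with $v\in K$ and $s\geq\tau$. As $\tau\to\infty$ it decreases to $K\times\{\infty\}$, so $\Lambda(\mathcal U_\tau)\to0$. Select a disjoint subfamily among the sets $S(v,s)$ with $s\geq\tau$ and $\Lambda(\widehat S(v,s))>\eta e^{-ns}$. By \eqref{eqEngulf} and \eqref{eqDisc}, the set of $v$ with $\limsup e^{ns}\Lambda(\widehat S(v,s))>\eta$ has measure at most $C\eta^{-1}\Lambda(\mathcal U_\tau)$. So it is null.
\end{proof}

\begin{lemma}[Convergence criterion]\label{lmFatou}
Let $f$ be locally Lipschitz on $U=\{d_K<3,\ r>r_0\}$, with $|\nabla f|\to0$ at infinity. Assume that there is $\zeta\in L^1(U,m)$, $\zeta\geq0$, such that
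\begin{equation}\label{eqFatouHyp}
\Big|\int\varphi\,\partial_rf\,dm\Big|\leq\int\big(|\varphi|\,\zeta+|\nabla\varphi|\,\zeta^{1/2}\big)dm
\end{equation}
for all Lipschitz functions $\varphi$ with compact support in $U$.
\begin{enumerate}[\upshape(a)]
\item If $f\geq0$, then $\liminf_{s\to\infty}f(\gamma_v(s))<\infty$ for almost every $v\in K$.
\item If $f$ is bounded, then $f(\gamma_v(s))$ converges for almost every $v\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
We write $f_s(v)=f(\gamma_v(s))$. Let $K'\subset K$ be compact and saturated, and let $s'>s$ be large. We take $\varphi=\chi(r)\min(1,(2-d_{K'})_+)$, where $\chi(\tau)=(1-d(\tau,[s,s']))_+$. Let $S'$ be the set of directions whose minimizing segment meets the support of $\varphi$, and let $\Theta=\int_{S'}\theta_{s-1}\,dv$.

Let $v\in S'$. By \eqref{eqExit} there is $\tau(v)$, infinite on $K'$, such that $\varphi\circ\gamma_v$ is the indicator function of $[s,s']\cap[0,\tau(v))$, and $\nabla\varphi=0$ along $\gamma_v$, outside three intervals of bounded length. We may assume that $d_{K'}<1$ along $\gamma_v$ between the times $s$ and $\tau(v)$. So $\int|\nabla\varphi|^2dm\leq C\Theta$ and
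\begin{equation}\label{eqFatouId}
\begin{aligned}
\int\varphi\,\partial_rf\,dm={}&\int_{K'}(f_{s'}-f_s)\,d\nu+\int_{S'}\int_s^{s'}\vartheta_\tau\,\partial_\tau f_\tau\,d\tau\,dv\\
&+O\Big(\Theta\sup_{r\geq s-1}|\nabla f|\Big).
\end{aligned}
\end{equation}
Here $\vartheta_\tau=\theta_\tau1_{\tau<\tau(v)}-\theta1_{K'}$ is non-negative and non-increasing in $\tau$, and $\int_{S'}\vartheta_s\,dv\leq\Theta-\nu(K')$. By the second mean value theorem, the inner integral equals $\vartheta_s(f_{\tau}-f_s)$ for some $\tau$ depending on $v$.

For (a), we take $K'=K$ and fix $s$. The inner integral is bounded below, so $\int_Kf_{s'}\,d\nu$ is bounded as $s'\to\infty$. We conclude by Fatou's lemma.

For (b), let $v$ satisfy Lemma \ref{lmDensity}. We apply \eqref{eqFatouId} to $K'=K(v,s)$, with $s+L$ in place of $s$, where $L$ is large and fixed. By Lemma \ref{lmContr}, $S'\subset S_R(v,s)$ with $R=1+Ce^{-L}+o(1)$, and $\varphi$ vanishes almost everywhere outside $\mathrm{Sh}(v,s-1)$. Hence $\Theta-\nu(K')\leq(Ce^{-L}+o(1))e^{-ns}$, and the left-hand side of \eqref{eqFatouId} is $o(e^{-ns})$ by \eqref{eqFatouHyp}. Moreover $f_{s+L}=f_s(v)+o(1)$ on $K'$. Since $L$ is arbitrary, we obtain
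\begin{equation}\label{eqMean}
\lim_{s\to\infty}\ \limsup_{s'\to\infty}\Big|\fint_{K(v,s)}f_{s'}\,d\nu-f_s(v)\Big|=0 .
\end{equation}

Suppose that $\liminf f_s<c_1<c_2<\limsup f_s$ on a set of positive measure. This set is saturated, so after shrinking $K$ we may assume that it equals $K$. Select a disjoint subfamily $K(v_i,s_i)$ among the sets $K(v,s)$ with $s$ large,
\[
\nu(K(v,s))\geq\tfrac12|\bB^n|e^{-ns}\quad\text{and}\quad\liminf_{s'\to\infty}\fint_{K(v,s)}f_{s'}\,d\nu\geq c_2 .
\]
By \eqref{eqMean}, almost every $v$ is the center of such sets with $s$ arbitrarily large. By \eqref{eqEngulf}, almost every $v$ outside the first $N$ selected sets lies in $S(v_i,s_i-4)$ for some $i>N$. Since $\sum e^{-ns_i}<\infty$, the selected sets cover almost all of $K$. Hence $\liminf\fint_Kf_{s'}\,d\nu\geq c_2$. In the same way $\limsup\fint_Kf_{s'}\,d\nu\leq c_1$, a contradiction.
\end{proof}

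\section{Construction of the charts}\label{secCharts}

Let $E$ be a regular set and $\lambda=30n$. The coordinates will solve
\begin{equation}\label{eqDrift}
\Delta u=\lambda\langle\omega,\nabla u\rangle,\qquad\text{that is,}\qquad\dv(t^{-\lambda}\nabla u)=0 .
\end{equation}
On $\bH^{n+1}$, with $\rho=e^{-b}$, this equation reads $\partial_\rho^2u+(\lambda+1-n)\rho^{-1}\partial_\rho u+\Delta_yu=0$. Its solutions are the harmonic functions on $\bR^{\lambda+2}=\bR^{\lambda+2-n}\times\bR^n$, away from $\{\rho=0\}$, that are radial in the first factor. The drift term thus enforces the Neumann condition at infinity.

\begin{prop}\label{propChart}
Every $v_0\in E$ has a compact saturated neighborhood $K$ in $E$ with the following property. There is a solution $u=(u^1,\dots,u^n)$ of \eqref{eqDrift}, defined on each set $\{d_K\leq R\}$ outside a compact set. Every divergent sequence $x_i$ with $d_K(x_i)$ bounded has a subsequence along which
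\[
\Phi_i(u-u(x_i))\to y\quad\text{locally uniformly}
\]
for some $\Phi_i\in GL_n(\bR)$, where $(b,y)$ are the coordinates of the limit $\bH^{n+1}$ centered at $\lim x_i$.
\end{prop}

\subsection{A weighted Neumann problem}
The geometry is not controlled away from the rays of $E$, so we work on a neighborhood of them. Let $R(s)\geq1$ tend to infinity. Let $\Omega$ be the union of all minimizing segments from $p$ to points of the balls $B(\gamma_v(s),R(s))$, $v\in E$, $s\geq0$. This set is open. By \eqref{eqExit}, if $R(s)$ grows slowly, each of these segments lies in $\{d_E<1\}$, except for an initial part of bounded length and a final part whose length depends only on $R(s)$. We can therefore choose $R(s)$ so that $\Omega$ is admissible.

Fix $s_*$ so large that, on $\Omega\cap\{r\geq s_*\}$, we have $\lambda|w-r|\leq\frac12$ and $J'/J\leq2$, and Lemma \ref{lmContr} holds with $\epsilon_3\leq\frac1{10}$. Let $\cW$ be the space of $f\in H^1_{loc}(\Omega)$ that vanish on $\{r\leq s_*\}$ and satisfy $\int_\Omega|\nabla f|^2t^{-\lambda}d\vol<\infty$. Along each segment, the logarithmic derivative of $e^{-\lambda s}\mathcal A(s,v)$ is at most $-28n$ for $s\geq s_*$. The one-dimensional Hardy inequality then gives
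\begin{equation}\label{eqHardy}
64n^2\int_\Omega f^2t^{-\lambda}d\vol\leq\int_\Omega|\nabla f|^2t^{-\lambda}d\vol\qquad\text{for }f\in\cW .
\end{equation}
For $s\geq s_*$, we call $u\in\cW$ a \emph{solution beyond $s$} if $\int_\Omega\langle\nabla u,\nabla f\rangle t^{-\lambda}d\vol=0$ for all $f\in\cW$ that vanish on $\{r\leq s\}$.

Fix $v\in E$. For $z\in\Omega$ with $r(z)\geq s$, consider the chains in $\Omega\cap\{r=s\}$, with steps of length at most $1$, that join $\gamma_v(s)$ to a point of a minimizing segment from $p$ to $z$. Let $D_s(z)\in[0,\infty]$ be the least number of steps of such a chain. Lemma \ref{lmContr} and Proposition \ref{propRegular} give the following properties.
\begin{enumerate}[(D1)]
\item $D_s(z)\leq D_s(z')+1$ if $d(z,z')\leq\frac14$.
\item $D_s\geq2D_{s-L}-1$ if $2\leq L\leq s-s_*$. Indeed, after moving a chain backward by $L$, we may drop every second point.
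\item $D_s\geq d(\gamma_v(s),\cdot)-1$ on $\Omega_s=\Omega\cap\{s<r<s+1\}$. In a limit centered at $\gamma_v(s)$, we eventually have $\frac12|y|-1\leq D_s\leq2|y|+2$ on compact subsets of $\{b>0\}$.
\end{enumerate}
We define a non-negative quadratic form, which depends on $v$, by
\[
H_s(u)=\inf_{c\in\bR}\int_{\Omega_s}(u-c)^2e^{-2nD_s}\,d\vol ,
\]
and we denote by $c_s$ the optimal constant.

\begin{lemma}[Agmon estimate]\label{lmAgmon}
If $u$ is a solution beyond $s$, then
\[
\int_{\Omega\cap\{r>s\}}(u-c_s)^2e^{-2nD_s}e^{-\lambda(r-s)}\,d\vol\leq CH_s(u).
\]
\end{lemma}

\begin{proof}
Let $D=\min(D_s,N)$ and $\psi(z)=\inf_{z'}(D(z')+4d'(z,z'))$, where $d'$ is the length distance of $\Omega\cap\{r>s\}$. Then $|\nabla\psi|\leq4$, and $D-1\leq\psi\leq D$ by (D1). Let $\chi=\min(1,(r-s)_+)\,e^{-n\psi}$. Testing the equation with $\chi^2(u-c_s)$, we get
\begin{align*}
\int|\nabla(\chi(u-c_s))|^2t^{-\lambda}&=\int|\nabla\chi|^2(u-c_s)^2t^{-\lambda}\\
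&\leq\int\big(2e^{-2n\psi}1_{\Omega_s}+32n^2\chi^2\big)(u-c_s)^2t^{-\lambda}.
\end{align*}
We absorb the last term by \eqref{eqHardy} and let $N\to\infty$.
\end{proof}

Together with (D2) and (D3), this shows that the integral defining $H_s$ has small tails. Namely, if $L\geq2$ and $u$ is a solution beyond $s-L$, then
\begin{equation}\label{eqTail}
\int_{\Omega_s\cap\{D_s\geq N\}}\big(1+(u-c_{s-L})^2\big)e^{-2nD_s}d\vol\leq C_L\,e^{-nN/2}\,(1+H_{s-L}(u)).
\end{equation}

\subsection{A three circles argument}

\begin{lemma}\label{lmBlow}
There is $L\geq2$ with the following property. Let $v_i\in E$, let $s_i,N_i\to\infty$, and let $u_i$ be solutions beyond $s_i-N_iL$ with
\[
H_{s_i-L}(u_i)=1,\qquad H_{s_i-NL}(u_i)\leq e^{3(N-1)L}\quad\text{for }1\leq N\leq N_i .
\]
Then, along a subsequence, $u_i-u_i(\gamma_{v_i}(s_i))$ converges locally uniformly to a non-zero linear function of $y$, and $H_{s_i}(u_i)>e^{-3L}$.
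\end{lemma}

\begin{proof}
By Lemma \ref{lmAgmon}, \eqref{eqLocal} and \cite{AH}, a subsequence converges to a solution $U$ of \eqref{eqDrift} on $\bH^{n+1}$. We regard $U$ as a function on $\bR^{\lambda+2}$, whose Lebesgue measure is a multiple of $\rho^{\lambda+1-n}d\rho\,dy$. For $R=e^{NL}$, Lemma \ref{lmAgmon} at the level $s_i-NL$ gives a constant $c$ such that
\[
\int_{\{\rho<R,\ |y|<R\}\subset\bR^{\lambda+2}}(U-c)^2\rho^{-2}\leq CR^{\lambda+3}.
\]
The finiteness of this integral makes the subspace $\{\rho=0\}$ removable, so $U$ is harmonic on $\bR^{\lambda+2}$. The mean of $(U-c)^2$ on the ball of radius $R$ is $O(R^3)$, so $U$ is affine. Being radial in the first factor, it equals $\ell\cdot y$ for some $\ell\in\bR^n$.

By (D3), and by \eqref{eqTail} at the level $s_i-L$, there is $C_0=C_0(n)$ such that
\begin{equation}\label{eqTwoLevels}
\liminf H_{s_i}(u_i)\geq C_0^{-1}|\ell|^2,\qquad\limsup H_{s_i-L}(u_i)\leq C_0\,e^{2L}|\ell|^2 .
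\end{equation}
So $\ell\neq0$, and it suffices to choose $L$ with $e^L>2C_0^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propChart}]
Let $f_0\geq0$ be a non-zero smooth function on $\bH^{n+1}$, radial in $y$, with compact support in $\{b<0\}$. Let $U=(U^1,\dots,U^n)$ be the Newtonian potential of $\rho^{-2}f_0\,y$ in $\bR^{\lambda+2}$, so that $\Delta U-\lambda\partial_bU=-f_0\,y$ on $\bH^{n+1}$. The first and second Euclidean derivatives of $U$ are bounded. Differentiating under the integral sign gives $dU(0)=c\,dy$ with $c>0$.

For large $s_0$, we transplant $f_0\,y$ to a function $f$ supported near $\gamma_{v_0}(s_0)$, using a Gromov--Hausdorff approximation that takes $r-s_0$ close to $b$. By \eqref{eqHardy} and the Lax--Milgram theorem, there is a weak solution $u\in\cW^n$ of $\dv(t^{-\lambda}\nabla u)=-t^{-\lambda}f$, and $\int_\Omega|u|^2e^{-\lambda(r-s_0)}d\vol\leq C$. Its components are solutions beyond $s_0$. Any limit of $u$ as $s_0\to\infty$ solves the same equation as $U$ and lies in $L^2(\bR^{\lambda+2},\rho^{-2})$. By the mean value property it equals $U$.

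We claim that, if $\tau$ and then $s_0$ are large enough, the set $K=E(v_0,s_0+\tau)$ satisfies
\begin{equation}\label{eqThree}
0<H_{s-L}(\ell\cdot u)\leq e^{3L}H_s(\ell\cdot u)
\end{equation}
for all $v\in K$, all unit vectors $\ell$ and all $s=s_0+\tau+NL$, $N\geq0$.

The maps $R^{-1}(U(R\rho,y_0+Ry)-U(0,y_0))$ are uniformly Lipschitz on $\bR^{\lambda+2}$ and tend to $c\,y$ as $R$ and $y_0$ tend to $0$. Arguing as for \eqref{eqTwoLevels}, we can therefore fix $\tau\geq2L$ such that, for each $N$, \eqref{eqThree} holds once $s_0$ is large enough in terms of $N$. If the claim failed for a sequence $s_0\to\infty$, the first $N$ at which it fails would tend to infinity. Multiples of $\ell\cdot u$ would then satisfy the hypotheses of Lemma \ref{lmBlow} and violate its conclusion. This proves the claim.

Let now $x_i$ be as in the statement. It stays at bounded distance from points $\gamma_{v_i}(s_i)$ with $v_i\in K$ and $s_i\in s_0+\tau+L\mathbb N$. Choose a basis of the span of $u^1,\dots,u^n$ that is orthonormal for $H_{s_i-L}$. By \eqref{eqThree}, Lemma \ref{lmBlow} applies to every unit combination of this basis. Modulo constants, the basis thus subconverges to $n$ independent linear functions of $y$.
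\end{proof}

\section{Estimates for the coordinates}\label{secEst}

Let $K$ and $u$ be given by Proposition \ref{propChart}. It remains to control the matrices $\Phi_i$. In this section $i,j$ run from $1$ to $n$, and repeated indices are summed. We set
\begin{gather*}
e_i=t\nabla u^i,\qquad Q_{ij}=\langle e_i,e_j\rangle,\qquad N_i=\langle\omega,e_i\rangle,\\
A_i=t\hess u^i+\omega\otimes e_i+e_i\otimes\omega-N_i\,g,\qquad\Gamma_{ij}=\langle A_i,A_j\rangle+\cR(e_i,e_j).
\end{gather*}
Thus $Q$ is the Gram matrix of the $du^i$, and $A_i/t$ is the Hessian of $u^i$, for the metric $t^{-2}g$. Let $\Qt(x)$ be the average of $Q$ for the weight $(1-d(x,\cdot))_+$, and let $P=\Qt^{-1}$.

\emph{At a point $x$, all quantities carrying indices $i,j$ are measured after the constant linear change of $u$ that makes $\Qt(x)$ the identity.} With this convention we put
\[
\Gamma=P^{ij}\Gamma_{ij},\qquad\beta(x)^2=\fint_{B(x,2)}|Q-\Qt(x)|^2 .
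\]
Since $\cR\geq0$, we have $|\Gamma_{ij}|+|A_i|^2\leq C\Gamma$ and $|\cR(\omega,e_i)|\leq\sqrt{\err\,\Gamma}$.

By \eqref{eqLocal} and \cite{AH}, the gradients in Proposition \ref{propChart} are locally bounded and converge strongly. The limit fields $e^b\nabla y^i$ are orthonormal and orthogonal to $\nabla b$. Hence, on $\{d_K\leq R\}$ and outside a compact set, $\Qt$ is positive definite and
\begin{equation}\label{eqSoft}
|e_i|\leq C,\qquad|\nabla\Qt|\leq C\beta,\qquad\beta(x)+\fint_{B(x,2)}|N|^2\to0\ \text{ as }x\to\infty .
\end{equation}
In particular, the normalizations at two points at bounded distance become equivalent, with constants tending to $1$, at infinity.

\subsection{Bochner formulas}
Let $\lambda'=\lambda+1-n>0$.

\begin{lemma}
We have $\dv_\mu e_i=\lambda'N_i$, and
\begin{gather}
\nabla Q_{ij}=A_i(e_j)+A_j(e_i),\label{eqDQ}\\
\nabla_\omega Q_{ij}=\langle e_i,\nabla N_j\rangle+\langle e_j,\nabla N_i\rangle-2T(e_i,e_j)+2(|\omega|^2-1)Q_{ij},\label{eqRadQ}\\
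\tfrac12\Delta Q_{ij}=\Gamma_{ij}+\tfrac\lambda2\big(\langle e_i,\nabla N_j\rangle+\langle e_j,\nabla N_i\rangle\big)+\lambda'N_iN_j+O(\err),\label{eqLapQ}\\
(\Delta-\lambda\nabla_\omega-\lambda')N_i=2\langle T,A_i\rangle+2\cR(\omega,e_i)-4T(\omega,e_i)+O(\err).\label{eqLapN}
\end{gather}
\end{lemma}

\begin{proof}
By polarization we may treat a single solution and drop the indices. From \eqref{eqOmega} and \eqref{eqDrift},
\begin{gather*}
\nabla_Xe=A(X)-\langle e,X\rangle\omega+NX,\qquad\tr A=\dv_\mu e=\lambda'N,\\
\nabla Q=2A(e),\qquad\nabla N=A(\omega)+T(e)+(1-|\omega|^2)e .
\end{gather*}
This gives \eqref{eqDQ} and \eqref{eqRadQ}. The Bochner formula for $u$, multiplied by $t^2$, reads
\begin{multline*}
\tfrac12\Delta Q-4A(\omega,e)+(2|\omega|^2-\Delta w)Q\\
=t^2|\hess u|^2+\lambda(\langle e,\nabla N\rangle-N^2)+\ric(e,e).
\end{multline*}
Since $t^2|\hess u|^2=|A|^2-4A(\omega,e)+2|\omega|^2Q+(2\lambda'+n-1)N^2$, we obtain \eqref{eqLapQ}. Finally, $N=\langle\nabla t,\nabla u\rangle$, so $\Delta N$ is the sum of the four terms
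\begin{align*}
2\langle\hess t,\hess u\rangle&=2\lambda N+2\langle T,A\rangle-4T(\omega,e)+O(\err),\\
\langle\nabla\Delta t,\nabla u\rangle&=(n+1)N+O(\err),\\
\langle\nabla t,\nabla\Delta u\rangle&=\lambda\nabla_\omega N-\lambda N+O(\err),\\
2\ric(\nabla t,\nabla u)&=2\cR(\omega,e)-2nN+O(\err).
\end{align*}
This is \eqref{eqLapN}.
\end{proof}

Let $\Xi^{ij}$ be a Lipschitz symmetric matrix with compact support. Integrating \eqref{eqLapQ} by parts against $\Xi^{ij}d\mu$, we get
\begin{equation}\label{eqKey}
\begin{aligned}
\frac n2\int\Xi^{ij}\nabla_\omega Q_{ij}\,d\mu={}&\int\Xi^{ij}\Gamma_{ij}\,d\mu\\
&+O\Big(\int\Big[|\nabla\Xi|(\sqrt\Gamma+|N|)+|\Xi|(|N|^2+\err)\Big]d\mu\Big).
\end{aligned}
\end{equation}

\subsection{The main estimate}

\begin{prop}\label{propMain}
The function $\Gamma+|N|^2+\beta^2+|Q-\Qt|^2$ is $m$-integrable on $\{d_K\leq10\}$ outside a compact set.
\end{prop}

\begin{proof}
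Fix a large $r_0$. For $s>r_0$, let $W=\{d_K\leq10,\ r_0\leq r\leq s\}$ and $\varphi=(1-d(\cdot,W))_+$. All integrals are taken with respect to $\mu$, and all constants are independent of $s$. By \eqref{eqLayer}, $\int|\nabla\varphi|^2\leq C$. For the same reason, if $f$ is bounded, $\int\varphi^2f$ and the integral of $f$ on $\{d_K\leq R,\ r_1\leq r\leq s-10\}$ differ by a bounded amount, for fixed $R\geq1$ and large $r_1$. We bound
\[
\cG=\int\varphi^2\,\Gamma
\]
in three steps.

\medskip\noindent$\bullet$ {\sc Step 1:} \emph{We have $\int\varphi^2(|\nabla N|^2+|N|^2)\leq C(1+\sqrt\cG)$.}

We multiply \eqref{eqLapN} by $-\varphi^2P^{ij}N_j$ and integrate. The left-hand side becomes
\begin{multline*}
\int\varphi^2(|\nabla N|^2+\lambda'|N|^2)+\int N_j\langle\nabla(\varphi^2P^{ij}),\nabla N_i\rangle\\
-\frac{\lambda-n}2\int N_iN_j\dv_\mu(\varphi^2P^{ij}\omega).
\end{multline*}
The last two terms are at most $C\int\big[(\varphi|\nabla\varphi|+\varphi^2\beta)|N|(|\nabla N|+|N|)+\varphi^2\err\big]$. The right-hand side is at most $C\int\varphi^2(\sqrt{\err\,\Gamma}+\sqrt\err\,|N|+\err)$. Since $N$ is bounded and $\beta$ is small, the claim follows from the Cauchy--Schwarz inequality.

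\medskip\noindent$\bullet$ {\sc Step 2:} \emph{We have $\cG\leq C\int\varphi^2\beta^2+C(1+\sqrt\cG)$.}

We apply \eqref{eqKey} with $\Xi=\varphi^2P$, and we compute its left-hand side a second time from \eqref{eqRadQ}. After an integration by parts, the terms containing $\nabla N$ contribute $O\big(\int|N|(\varphi|\nabla\varphi|+\varphi^2\beta+\varphi^2|N|)\big)$.

The term $P^{ij}T(e_i,e_j)$ is linear in $T$, and we use the dimension of $M$ to handle it. Let $\mathsf E$ be the \emph{square} matrix whose columns are $e_1,\dots,e_n,\omega$ in an orthonormal frame. Since $\mathsf E\mathsf E^\top$ and $\mathsf E^\top\mathsf E$ have the same eigenvalues,
\[
|P^{ij}e_i\otimes e_j+\omega\otimes\omega-g|\leq C\big(|Q-\Qt|+|N|+\big||\omega|^2-1\big|\big).
\]
Therefore
\[
P^{ij}T(e_i,e_j)=\tr T-T(\omega,\omega)+O(\err+|Q-\Qt|^2+|N|^2).
\]
By \eqref{eqOmega}, $\tr T=O(\err)$ and $T(\omega,\omega)=\frac12\nabla_\omega(|\omega|^2-1)+O(\err)$. After one more integration by parts, these two terms contribute $O(1)$. Altogether,
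\[
\cG\leq C\int(\varphi|\nabla\varphi|+\varphi^2\beta)(\sqrt\Gamma+|N|)+C\int\varphi^2(|N|^2+|Q-\Qt|^2)+C .
\]
On $B(x,1)$ we have $|\Qt-\Qt(x)|\leq C\beta(x)$, so the average of $|Q-\Qt|^2$ on this ball is at most $C\beta(x)^2$. By Fubini's theorem,
\begin{equation}\label{eqQQ}
\int\varphi^2|Q-\Qt|^2\leq C\int\varphi^2\beta^2+C .
\end{equation}
The claim now follows from Step 1.

\medskip\noindent$\bullet$ {\sc Step 3:} \emph{For large $L$, we have $\int\varphi^2\beta^2\leq Ce^{-2L}\cG+C_L(1+\sqrt\cG)$.}

It is enough to integrate over the points $x$ off the cut locus with $d_K(x)\leq1$ and $r_L\leq r(x)\leq s-10$, where $r_L$ is large. Let $I=[r(x)-L,\ r(x)-L+e^{-L}]$. For $z\in B(x,2)$ and $\tau\in I$, let $z_\tau$ be the point of the segment $[p,z]$ at distance $\tau$ from $p$. By Lemma \ref{lmContr}, $z_\tau$ lies in $B'=B(x^{-L},Ce^{-L})$, and both $B'$ and $[z_\tau,z]$ lie in $W$.

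By volume comparison along the segments, the map $(z,\tau)\mapsto z_\tau$ sends the normalized measure of $B(x,2)\times I$ to a measure of density at most $Ce^{(n+1)L}\leq C/\vol B'$. Here we used that $\vol B(x,2)$ is bounded below. The Poincar\'e inequality on $B'$ and \eqref{eqDQ} then give
\[
\beta(x)^2\leq Ce^{-2L}\fint_{B'}\Gamma+C\fint_{B(x,2)\times I}|Q(z)-Q(z_\tau)|^2 .
\]
By \eqref{eqDQ} and \eqref{eqRadQ},
\[
|\partial_rQ|\leq|\nabla_\omega Q|+|\omega-\nabla r|\,|\nabla Q|\leq C\big(|\nabla N|+\sqrt\err\big)+C\sqrt{\err\,\Gamma}.
\]
Since $Q$ is bounded, the contribution of the last term need not be squared, and we get
\[
|Q(z)-Q(z_\tau)|^2\leq C_L\int_{[z_\tau,z]}\big(|\nabla N|^2+\err+\sqrt{\err\,\Gamma}\big).
\]
We integrate in $x$ using \eqref{eqBack}, doubling and Fubini's theorem, and we conclude by Step 1.

\medskip
For $L$ large, Steps 2 and 3 give $\cG\leq C_L(1+\sqrt\cG)$. So $\cG$ is bounded as $s\to\infty$. The other terms are then controlled by Step 1, Step 3 and \eqref{eqQQ}.
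\end{proof}

\subsection{Convergence of the Gram matrix}

\begin{prop}\label{propGram}
For $\nu$-almost every $v\in K$, $\Qt(\gamma_v(s))$ converges to a positive definite matrix $Q_\infty(v)$.
\end{prop}

\begin{proof}
Let $\mathcal F$ be a smooth function on the cone of positive definite matrices. We assume that its first two derivatives at each $Q$ are bounded uniformly for the norm $|Q^{-1/2}\,\cdot\,Q^{-1/2}|$. Then $f=\mathcal F(\Qt)$ satisfies $|\nabla f|\leq C\beta\to0$. Given $\varphi$, let $\Xi=\varphi\,d\mathcal F(\Qt)$, so that $|\Xi|\leq C|\varphi|$ and $|\nabla\Xi|\leq C(|\nabla\varphi|+|\varphi|\beta)$. We have
\[
\int\varphi\,\nabla_\omega f\,d\mu=\int\Xi^{ij}\nabla_\omega Q_{ij}\,d\mu+\int(Q-\Qt)_{ij}\dv_\mu(\Xi^{ij}\omega)\,d\mu .
\]
Replacing $\nabla_\omega f\,d\mu$ by $\partial_rf\,dm$ costs $O(\int|\varphi|\err\,dm)$. So \eqref{eqKey} shows that \eqref{eqFatouHyp} holds with
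\[
\zeta=C\big(\Gamma+|N|^2+\beta^2+|Q-\Qt|^2+\err\big),
\]
which is integrable by Proposition \ref{propMain}.

We first take $\mathcal F(Q)=\log(\tr Q+\tr Q^{-1})$. By Lemma \ref{lmFatou}(a), for almost every $v$ the path $\Qt(\gamma_v(s))$ has a positive definite accumulation point. We then let $\mathcal F$ run over a countable uniformly dense family of smooth functions with compact support. By Lemma \ref{lmFatou}(b), for almost every $v$ the path converges to this point.
\end{proof}

\section{The conformal infinity}\label{secEnd}

We now prove Theorem \ref{thmMain}. By Propositions \ref{propRegular}, \ref{propChart} and \ref{propGram} and Egorov's theorem, almost all of $\Sigma$ is covered by countably many regular sets $K$, each with a map $u$ as in Proposition \ref{propChart}, on which $\Qt(\gamma_v(s))\to Q_\infty(v)$ uniformly. Saturation preserves the uniform convergence because $|\nabla\Qt|\to0$. All these properties pass to compact saturated subsets. So we may subdivide the sets $K$ and, by inner regularity of $\nu$, make them disjoint. We set $\gbar=Q_\infty^{-1}$. Assertion (i) is Proposition \ref{propRegular}.

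\medskip\noindent\textbf{Proof of (ii).}
By \eqref{eqSoft}, $|\nabla u|\leq Ce^{-r}$ near the rays of $K$. So $u(\gamma_v(s))$ converges uniformly to a continuous map $u_\infty$, which is constant on equivalence classes. On $B(\gamma_v(s),R)$ we have $Q\to Q_\infty(v)$, $N\to0$ and $\omega-\nabla r\to0$ in mean square, and $w-r\to0$ uniformly. This gives (ii).

\medskip\noindent\textbf{Proof of (iii).}
Let $x_i=\gamma_{v_i}(s_i)$ with $v_i\in K$ and $s_i\to\infty$. The matrices of Proposition \ref{propChart} satisfy $e^{-2s_i}\Phi_iQ_\infty(v_i)\Phi_i^\top\to\mathrm{Id}$. Hence, along a subsequence and up to an orthogonal transformation,
\begin{equation}\label{eqBlowU}
e^{s_i}Q_\infty(v_i)^{-1/2}(u-u(x_i))\to y .
\end{equation}
The limit is constant on vertical lines, so $u(\gamma_v(s+1))-u(\gamma_v(s))=o(e^{-s})$. By summation, $u_\infty(v)-u(\gamma_v(s))=o(e^{-s})$ uniformly on $K$. If $\varrho(v,v')=e^{-s}$, then $\delta_s(v,v')=1$. So \eqref{eqDist} and \eqref{eqBlowU} give
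\[
|u_\infty(v)-u_\infty(v')|_{\gbar(v)}=(1+o(1))\,e^{-s}.
\]
By Lemma \ref{lmContr}, $\varrho\leq Ce^{-s}$ on $K(v,s)\times K(v,s)$. After subdividing $K$ by such sets, the two quantities in (iii) are thus comparable on all of $K\times K$.

\medskip\noindent\textbf{Proof of (iv).}
By (iii) and \eqref{eqDisc}, the image of $\nu|_K$ is at most a multiple of the Lebesgue measure. Conversely, let $K'\subset K$ be compact and saturated, and let $N_s$ be the cardinality of a maximal subset of $K'$ whose points satisfy $\delta_s>1$ pairwise. Then $u_\infty(K')$ is covered by $N_s$ balls of radius $Ce^{-s}$. By \eqref{eqLayer} and the lower bound on the volume of balls, $\limsup N_se^{-ns}\leq C\nu(K')$. So the image of $\nu|_K$ is comparable to the Lebesgue measure on $u_\infty(K)$.

By (iii) and Lemma \ref{lmDensity}, for almost every $v$ this image gives mass $(|\bB^n|+o(1))\eta^n$ to the $\gbar(v)$-ball of radius $\eta$ about $u_\infty(v)$. Its density is therefore $\sqrt{\det\gbar}$.

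\medskip\noindent\textbf{Change of base point.}
Condition \eqref{R} holds at $q$ with a translate of $\kappa$. We mark the objects attached to $q$ with the index $q$. The function $\err_q$ is $m$-integrable at infinity. By Lemma \ref{lmEgorov} and Egorov's theorem, we may assume that the union of the rays of $K$ is also admissible for $q$, and that the limit defining $b_q$ is uniform on $K$.

In any limit $\bH^{n+1}$ along these rays, $r$ and $r_q$ give two Busemann functions whose difference is bounded, hence constant. So minimizing geodesics issued from $q$ also converge to vertical lines, and the proof of Lemma \ref{lmContr} applies to them. In particular, for $v\in K$, the segments from $q$ to $\gamma_v(s)$ subconverge to a ray equivalent to $\gamma_v$. Moreover every such ray $\gamma$ from $q$ satisfies
\[
d\big(\gamma(s+b_q(v)),\gamma_v(s)\big)\to0,\qquad\text{uniformly in }v\in K .
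\]
The directions of these rays thus form a set $K_q$ which is regular for $q$ and has the same image in $M(\infty)$ as $K$. On it, $\varrho_q=(e^{-b_q}+o(1))\varrho$ as $\varrho\to0$. So (iii) holds on $K_q$ with the same map $u_\infty$ and with the metric $e^{-2b_q}\gbar$. The proof of (iv) used only regularity and (iii). It gives $\nu_q=e^{-nb_q}\nu$ on $K/\!\sim$.

Finally, the sets $K_q$ cover $\nu_q$-almost all of $\Sigma_q$. Otherwise, exchanging $p$ and $q$, we would find a set of positive $\nu$-measure disjoint from all the sets $K$. This completes the proof of Theorem \ref{thmMain}. \qed

\section{Bounded harmonic functions}\label{secHarm}

We prove Theorem \ref{thmHarm}. Here $\kappa=0$ and $J=2\sinh$, so $\theta\leq2^{-n}$ at every base point.

\medskip\noindent\textbf{Existence of limits.}
Let $f$ be bounded and harmonic. Then $\nabla f$ is bounded. If $\chi$ is a cut-off function of $r$ whose gradient is supported in an annulus of width $1$, then
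\[
2\int\chi|\nabla f|^2d\mu=-\int\langle\nabla\chi,\nabla f^2\rangle\,d\mu-n\int f^2\dv_\mu(\chi\omega)\,d\mu\leq C .
\]
So $|\nabla f|^2$ is $m$-integrable. By Lemma \ref{lmEgorov}, the Poincar\'e inequality and \eqref{eqLocal}, we have $|\nabla f|\to0$ on $\{d_K<3\}$ for regular sets $K$ that exhaust $\nu$. Moreover $n\int\varphi\,\nabla_\omega f\,d\mu=\int\langle\nabla\varphi,\nabla f\rangle\,d\mu$, so \eqref{eqFatouHyp} holds with $\zeta=C(|\nabla f|^2+\err)$. By Lemma \ref{lmFatou}, $f$ converges along almost every ray. The limit is constant on equivalence classes.

\medskip\noindent\textbf{The Dirichlet problem.}
Let $\psi:\partial M\to[0,1]$ be measurable, and set
\[
f_\psi(q)=\frac{2^n}{|\bS^n|}\int\psi\,e^{-nb_q}\,d\nu .
\]
As a function of $q$, $b_q(v)$ has gradient of length $1$ and Laplacian at most $n$. So $f_\psi$ is subharmonic. By Theorem \ref{thmMain}, $f_\psi+f_{1-\psi}=2^n\nu_q(\Sigma_q)/|\bS^n|\leq1$. Perron's method thus gives a harmonic function $f$ with
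\[
f_\psi\leq f\leq1-f_{1-\psi}.
\]
To see that $f$ has boundary value $\psi$, it suffices to show that $\liminf f_\psi(\gamma_v(s))\geq\psi(v)$ almost everywhere, for every $\psi$.

By Lusin's theorem we may assume that $\psi$ is continuous on $K$. Let $v\in K$ satisfy Lemma \ref{lmDensity}. By Lemma \ref{lmContr}, $e^{ns}\nu(K\cap S_R(v,s))\to|\bB^n|R^n$ for every $R$. Let $q=\gamma_v(s)$ and $v'\in K\cap S_R(v,s)$. We have $b_q(v')\leq d(q,\gamma_{v'}(s+L))-s-L$ for all $L$, so \eqref{eqDist} gives
\[
b_q(v')\leq-s+\log(1+\delta_s(v,v')^2)+o(1).
\]
Therefore
\[
\liminf_{s\to\infty}f_\psi(\gamma_v(s))\geq\frac{2^n\psi(v)}{|\bS^n|}\int_{\bR^n}\frac{dy}{(1+|y|^2)^n}=\psi(v).
\]
This proves (a).

\medskip\noindent\textbf{The equality case of Cheng's estimate.}
Li and Wang \cite[Section 1]{LW1} proved that, if $\lambda_0(M)>0$, the minimal Green function $G$ with pole $q$ satisfies
\[
\int_{B(q,s+1)\setminus B(q,s)}G^2\,d\vol\leq C_q\,e^{-2\sqrt{\lambda_0}\,s}\qquad\text{for }s\geq1 .
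\]
Let $\lambda_0=n^2/4$, and let $f$ be bounded and harmonic. If $\chi$ is a cut-off function with gradient supported in $\{s<r<s+1\}$, then $f(q)=\int\langle f\nabla G-G\nabla f,\nabla\chi\rangle\,d\vol$ for large $s$. The Caccioppoli inequality for $f$ and $G$ gives
\[
f(q)^2\leq C_q\int_{s-1<r<s+2}f^2\,dm=C_q\int_S\int_{s-1}^{s+2}f(\gamma_v(\tau))^2\,\theta_\tau(v)\,d\tau\,dv .
\]
Taking $f=1$ and letting $s\to\infty$, we get $\nu(\Sigma)>0$. If $f$ tends to $0$ along $\nu$-almost every ray, the right-hand side tends to $0$ by dominated convergence, so $f=0$. Together with (a), this proves (b). \qed

\end{document}
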